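\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\renewcommand{\mathcal}{\mathscr}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\1}{{\bf 1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{stat}{Statement}[section]
\newtheorem{prop}[stat]{Proposition}
\newtheorem{cor}[stat]{Corollary}
\newtheorem{thm}[stat]{Theorem}
\newtheorem{lem}[stat]{Lemma}
\theoremstyle{definition}\newtheorem{remark}[stat]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Equivalence of hitting sets for systems of non-linear stochastic heat equations in spatial dimension $k\geq1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
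\maketitle

\begin{abstract}
We study systems of $d$ non-linear stochastic heat equations on $\R^k$, with Lipschitz coefficients and elliptic multiplicative noise that is white in time and has a Riesz covariance of exponent $\beta$ in space. Set $H=\frac{2-\beta}{2}$ and $Q=\frac{k+2}{H}$. We prove that if $d>Q-2$, then on compact windows the law of each level set of the solution is equivalent to the law of the zero set of the linear, Gaussian equation. This is a special case of a Girsanov-type theorem for the diffusion coefficient. If the coefficients of two systems agree to order $\gamma$ on a closed set $A\subset\R^d$, and $E$ is a compact set of space-time points with $H^{-1}\dim E+\dim A<d+2\gamma$, then the visits of the two solutions to $A$ during $E$ have equivalent laws. We show that the threshold $d+2\gamma$ cannot be raised. The proof uses a multiscale coupling and no Malliavin calculus.
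\end{abstract}

\section{Introduction and main results}

This paper concerns the $\R^d$-valued solution $u$ of
\begin{equation}\label{spde}
\frac{\partial u}{\partial t}=\frac12\Delta u+\sigma(u)\,\dot F+b(u),\qquad u(0,x)=0,
\end{equation}
where $t\geq0$, $x\in\R^k$, $\sigma:\R^d\to\R^{d\times d}$ and $b:\R^d\to\R^d$. The noise is centered and Gaussian, with
\[
\E[\dot F^i(t,x)\dot F^j(s,y)]=\delta_{ij}\,\delta(t-s)\,|x-y|^{-\beta},\qquad 0<\beta<2\wedge k.
\]
We also allow $k=\beta=1$, in which case $\dot F$ stands for space-time white noise. We write $v$ for the Gaussian solution obtained when $\sigma\equiv I_d$ and $b\equiv0$, and we set
\[
H=\frac{2-\beta}{2},\qquad Q=\frac{k+2}{H}=\frac{4+2k}{2-\beta}.
\]

The potential theory of \eqref{spde} began with {\sc Mueller and Tribe} \cite{MT02} and {\sc Dalang, Khoshnevisan and Nualart} \cite{DKN07,DKN09}. For general $k$ and smooth coefficients, the latter authors \cite{DKN13} obtained the Gaussian bounds on hitting probabilities, up to an arbitrarily small loss in the exponents. They deduced that points are polar if $d>Q$ and non-polar if $d<Q$, and left the case $d=Q$ open. {\sc Dalang and Pu} \cite{DP20} removed the loss from the lower bound. {\sc Dalang, D.~Nualart and Pu} \cite{DNP25} removed it from the upper bound, for white noise and independent components.

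More is known about $v$. Points are polar when $d=Q$, by {\sc Dalang, Mueller and Xiao} \cite{DMX17}, and {\sc Lee and Xiao} \cite{LX23a} found the exact Hausdorff measure function of the level sets. For non-linear systems with white noise and $d=6$, almost all points are polar \cite{DMX21}; the preprint \cite{LX23b} addresses all points in that setting.

The non-linear results above each show, by a separate argument, that one property of $v$ survives the non-linearity. One would like to know whether the visits of $u$ to a target have the same null events as those of $v$. Girsanov's theorem does not answer this. Changing $\sigma$ makes the laws of the solutions mutually singular in general (see \cite{PT07}), and, as noted in \cite{DKN13}, in higher spatial dimensions the theorem does not even remove the drift. We show that equivalence of laws is restored when one looks only at the visits to a sufficiently thin target.

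We write $p=(t,x)$ for a space-time point and use the parabolic metric given by $\|p\|=\max(|t|^{1/2},|x|)$. For a compact set $E$ of space-time points, $\dim E$ is its upper Minkowski dimension in this metric. Thus a rectangle $I\times J$ with non-empty interior has dimension $k+2$. For a closed set $A\subset\R^d$, $\dim A$ is the supremum of the upper Minkowski dimensions of its bounded subsets. The \emph{trace} of a continuous function $f$ is the compact set
\[
\cT_{E,A}(f)=\{(p,f(p)):\ p\in E,\ f(p)\in A\}.
\]
It records when and where $f$ visits $A$, and which points of $A$ it visits. Compact sets carry the Borel $\sigma$-field of the Hausdorff metric, with $\varnothing$ as an isolated point. Two laws are \emph{equivalent} if they have the same null sets.

We use the following hypotheses on the coefficients.
\begin{itemize}
\item[{\bf P1}] $\sigma$ and $b$ are globally Lipschitz, and $\sigma$ is bounded.
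\item[{\bf P2}] $\sigma(y)$ is invertible for all $y$, and $\sigma^{-1}$ is bounded.
\end{itemize}
The third hypothesis concerns two pairs $(\sigma_1,b_1)$ and $(\sigma_2,b_2)$, a non-empty closed set $A$ and a number $\gamma\geq1$.
\begin{itemize}
\item[{\bf P3}] There is $C_0$ such that, whenever $\dist(y,A)\leq1$,
\[
|\sigma_1(y)-\sigma_2(y)|\leq C_0\dist(y,A)^\gamma,\qquad |b_1(y)-b_2(y)|\leq C_0\dist(y,A)^{\gamma+1-2/H}.
\]
The second inequality is required only if $\gamma+1-2/H>0$.
\end{itemize}
Under {\bf P1}, hypothesis {\bf P3} with $\gamma=1$ says only that $\sigma_1=\sigma_2$ on $A$.

\vskip 12pt
Our main result is the following.

\begin{thm}\label{main}
For $i=1,2$, let $u^i$ solve \eqref{spde} with coefficients $(\sigma_i,b_i)$ satisfying {\bf P1} and {\bf P2}. Let $E\subset(0,T]\times\R^k$ be compact and let $A\subset\R^d$ be closed. Assume {\bf P3} and
\begin{equation}\label{cond}
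\frac{\dim E}{H}+\dim A<d+2\gamma.
\end{equation}
Then the laws of $\cT_{E,A}(u^1)$ and $\cT_{E,A}(u^2)$ are equivalent.
\end{thm}

In particular, the first hitting times of $A$ have equivalent laws, and so do the sets of points of $A$ that are visited.

When $A$ is a point, we can take the second system to be linear. For a rectangle $E$, let $L^z(f)$ denote the local time of $f$ at $z$, that is, the weak limit as $\e\downarrow0$ of the measures $\1_E(p)\1_{\{|f(p)-z|\leq\e\}}\,dp\,/\vol B(z,\e)$, when it exists.

\begin{cor}\label{gauss}
Assume {\bf P1} and {\bf P2}. Let $z\in\R^d$ and let $E\subset(0,T]\times\R^k$ be compact.
\begin{itemize}
\item[\textnormal{(a)}] If $\dim E<H(d+2)$, then $u^{-1}(z)\cap E$ and $v^{-1}(0)\cap E$ have equivalent laws. When $d>Q-2$, this applies to every $E$.
\item[\textnormal{(b)}] If $Q-2<d<Q$ and $E$ is a rectangle, then $L^z(u)$ exists a.s., and the pairs
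\[
\big(u^{-1}(z)\cap E,\ |\det\sigma(z)|\,L^z(u)\big)\quad\text{and}\quad\big(v^{-1}(0)\cap E,\ L^0(v)\big)
\]
have equivalent laws.
\end{itemize}
\end{cor}

So for $d>Q-2$, every almost sure property of the Gaussian level set holds for the non-linear one, and so does every property that has positive probability. The exact Hausdorff measure function of \cite{LX23a} is one example. Another is emptiness, which covers the case left open in \cite{DKN13}.

\begin{cor}\label{polar}
Assume {\bf P1} and {\bf P2}. If $d\geq Q$, then every point is polar for $u$ on $(0,\infty)\times\R^k$.
\end{cor}

In all lower dimensions, the null events of a level set are determined by finitely many numbers.

\begin{cor}\label{jets}
Let $d\leq Q$ and $\ell=\lfloor(Q-d)/2\rfloor$. Consider two systems with smooth coefficients satisfying {\bf P1} and {\bf P2}, whose Taylor polynomials of degree $\ell$ at $z$ coincide. Then their level sets at $z$ have equivalent laws on every compact $E\subset(0,T]\times\R^k$.
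\end{cor}

For space-time white noise, $\ell=2$ if $d\in\{1,2\}$, $\ell=1$ if $d\in\{3,4\}$, and $\ell=0$ if $d\in\{5,6\}$.

The next result shows that, for every $k$, $\beta$ and $\gamma$, the right-hand side of \eqref{cond} cannot be increased.

\begin{thm}\label{sharp}
Let $d\geq2$ and $\gamma\geq1$. Let $E\subset(0,T]\times\R^k$ be a compact rectangle with non-empty interior, and $A=\{y:y_1=\dots=y_{d-1}=0\}$. Suppose that
\[
\frac{\dim E}{H}+\dim A=Q+1>d+2\gamma.
\]
Then there are two systems satisfying {\bf P1}, {\bf P2} and {\bf P3}, with $\sigma_1\equiv I_d$ and $b_1=b_2=0$, such that neither of the laws of $\cT_{E,A}(u^1)$ and $\cT_{E,A}(u^2)$ is absolutely continuous with respect to the other.
\end{thm}

Theorem \ref{main} is deduced from the following coupling, whose construction occupies most of the paper. We regard solutions as random elements of $C([0,T]\times\R^k,\R^d)$, with the topology of locally uniform convergence.

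\begin{thm}\label{coupling}
Under the hypotheses of Theorem \ref{main}, for every $\e>0$ there are random fields $U$ and $\tilde U$ on one probability space such that $U$ has the law of $u^1$, the law of $\tilde U$ is absolutely continuous with respect to that of $u^2$, and, with probability at least $1-\e$,
\begin{equation}\label{close}
|U(p)-\tilde U(p)|\leq\tfrac12\big(\dist(U(p),A)\wedge1\big)^{\gamma+1/2}\qquad\text{for all }p\in E.
\end{equation}
\end{thm}

\begin{remark}
(a) The idea is as follows. Where $u^1$ is at distance $\delta$ from $A$, the two equations differ by a noise of size $\delta^\gamma$. The solution needs a parabolic distance of about $\rho=\delta^{1/H}$ to reach $A$. We let this excess noise act up to distance $\rho$, and then cancel it exactly with a smooth adapted shift of $\dot F$. The Cameron--Martin cost is about $\delta^{2\gamma}\rho^{-k-2}=\delta^{2\gamma-Q}$ per unit of space-time volume. Condition \eqref{cond} makes the total cost finite.

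(b) Steering one solution towards another and paying through Girsanov's theorem is the method of generalized couplings; see \cite{BKS20,KS20,BM24}. What we add is a control that acts at a scale depending on the solution, and that makes two solutions with different diffusion coefficients agree exactly on a random fractal set. The statement of Theorem \ref{main} is reminiscent of the perturbation theorems for elliptic measure in \cite{FKP91}.

(c) We do not treat equality in \eqref{cond}. Theorem \ref{sharp} concerns the zero set of $d-1$ coordinates, marked by the values of the last coordinate. It does not prove that $d>Q-2$ is necessary for the unmarked level set of Corollary \ref{gauss}.
\end{remark}

\section{Proof of Theorem \ref{main} and Corollaries \ref{gauss}--\ref{jets} (assuming Theorem \ref{coupling})}

We first fix the framework. Let $\cL=\partial_t-\frac12\Delta$, and let $S(t,x)=(2\pi t)^{-k/2}e^{-|x|^2/(2t)}$ for $t>0$, with $S=0$ for $t\leq0$. For functions on $[0,T]\times\R^k$, set
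\begin{align*}
\|\phi\|_\cH^2&=\int_0^Tdt\iint\phi(t,x)\,|x-y|^{-\beta}\phi(t,y)\,dx\,dy
=c_{k,\beta}\int_0^Tdt\int|\xi|^{\beta-k}|\hat\phi(t,\xi)|^2d\xi,\\
\|g\|_*^2&=c_{k,\beta}^{-1}\int_0^Tdt\int|\xi|^{k-\beta}|\hat g(t,\xi)|^2d\xi,
\end{align*}
where the hat is the Fourier transform in $x$. For white noise, both are the $L^2$-norm. The two norms are dual, so that $|\int\phi g|\leq\|\phi\|_\cH\|g\|_*$. Since $|\xi|^{k-\beta}\leq\varrho^{\beta-k}(1+|\varrho\xi|^{2k})$ for every $\varrho>0$,
\begin{equation}\label{dual}
\|g\|_*^2\leq C\varrho^{\beta-k}\sum_{|\alpha|\leq k}\varrho^{2|\alpha|}\,\|\partial_x^\alpha g\|_{L^2}^2.
\end{equation}

A \emph{source} is an expression $\mu=\Phi\dot F+f$, where $\Phi$ and $f$ are predictable. For a kernel $K$ that vanishes at negative times, we write
\[
K*\mu(p)=\int K(p-q)\Phi(q)\,F(dq)+\int K(p-q)f(q)\,dq,
\]
where the first integral is that of \cite{W86,D99}. Let $\|\cdot\|_m$ be the norm of $L^m(\Omega)$, $m\geq2$. The Burkholder and Minkowski inequalities give
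\begin{equation}\label{bdg}
\Big\|\int\phi(q)\Phi(q)\,F(dq)\Big\|_m\leq C_m\,\big\||\phi|\big\|_\cH\,\sup_q\|\Phi(q)\|_m
\end{equation}
for deterministic $\phi$.

Equation \eqref{spde} means $u=S*(\sigma(u)\dot F+b(u))$. Under {\bf P1}, Picard iteration gives a unique solution with bounded moments \cite{D99}, and its law is determined by $\sigma$ and $b$. By \eqref{bdg} and Lemma \ref{incr},
\begin{equation}\label{holder}
\|u(p)\|_m\leq C_m,\qquad\|u(p)-u(p')\|_m\leq C_m\|p-p'\|^H
\end{equation}
on $[0,T]\times\R^k$. We always use continuous versions.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that \eqref{close} holds, and let $p\in E$. If $U(p)\in A$, then $\tilde U(p)=U(p)$. If $U(p)\notin A$, then $|U(p)-\tilde U(p)|<\dist(U(p),A)$, so $\tilde U(p)\notin A$. Hence $\cT_{E,A}(U)=\cT_{E,A}(\tilde U)$.

The map $\cT_{E,A}$ is upper semicontinuous, hence Borel. If a Borel set is null for $\cT_{E,A}(u^2)$, then it is null for $\cT_{E,A}(\tilde U)$. It therefore has probability at most $\e$ for $\cT_{E,A}(u^1)$, and $\e$ is arbitrary. The hypotheses are symmetric in the two systems, which gives the converse.
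\end{proof}

\begin{proof}[Proof of Corollary \ref{gauss}]
Take $A=\{z\}$, $\gamma=1$, $(\sigma_1,b_1)=(\sigma,b)$, $\sigma_2\equiv\sigma(z)$ and $b_2\equiv0$, so that $u^2=\sigma(z)v$. Choose a smooth function $\varphi$, with compact support in $(0,\infty)\times\R^k$, that equals $\sigma(z)^{-1}z$ on $E$. Then $\varphi=S*\cL\varphi$ and $\|\cL\varphi\|_*<\infty$. By the Cameron--Martin theorem, $v-\varphi$ and $v$ have equivalent laws (this shift of the level is used in \cite{MT02}). Since $u^2-z=\sigma(z)(v-\varphi)$ on $E$, part (a) follows from Theorem \ref{main}.

For (b), note that if \eqref{close} holds, then for every $\theta\in(0,1)$ and all small $r$, we have on $E$
\[
\{|\tilde U-z|\leq(1-\theta)r\}\subset\{|U-z|\leq r\}\subset\{|\tilde U-z|\leq(1+\theta)r\},
\]
and likewise with $U$ and $\tilde U$ exchanged. So $L^z(U)$ exists if and only if $L^z(\tilde U)$ does, and they are then equal. The proof of Theorem \ref{main} therefore applies to the level set and the local time jointly.

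When $d<Q$, the field $v$ a.s.\ has an occupation density on each subrectangle of $E$, jointly continuous in the level and the subrectangle; see \cite[Theorem 8.2]{X09} and \cite[Section 5]{LX23a}. Consequently $L^z(u^2)$ exists and equals $|\det\sigma(z)|^{-1}L^0(v-\varphi)$. This proves (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{polar}]
The set $v^{-1}(0)\cap E$ is a.s.\ empty for every compact rectangle $E\subset(0,\infty)\times\R^k$. This is proved in \cite{DKN07,DKN13} for $d>Q$, and in \cite{DMX17} for $d=Q$. Now apply Corollary \ref{gauss}(a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{jets}]
Hypothesis {\bf P3} holds with $A=\{z\}$ and $\gamma=\ell+1$. Moreover, $\dim E/H\leq Q<d+2\gamma$.
\end{proof}

\section{Preliminary estimates}

\subsection{Small balls}

The next lemma replaces the density bounds of \cite{DKN13}. Its proof iterates the one-step freezing of the coefficient used in \cite{FP10}.

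\begin{lem}\label{small}
Assume {\bf P1} and {\bf P2}. For $t_0>0$ and $\alpha<d$, there is $C$ such that $\P\{|u(t,x)-y|\leq\e\}\leq C\e^\alpha$ for all $t\in[t_0,T]$, $x\in\R^k$, $y\in\R^d$ and $\e>0$.
\end{lem}

\begin{proof}
Let $\pi(\e)$ be the supremum of these probabilities. For small $\e$, define $r$ by $r^H=\e^{2/3}$, and write
\[
u(t,x)=X+\sigma(u(t-r^2,x))\,Y+Y'.
\]
Here $X$ is the part of the mild formula coming from times before $t-r^2$, and $Y=\int_{t-r^2}^t\int S(t-s,x-x')\,F(ds,dx')$. The vector $Y$ is Gaussian with covariance $c\,r^{2H}I_d$, and is independent of the past at time $t-r^2$.

For $0<t-s\leq r^2$, we have $S(t-s,x-x')(r+|x-x'|)^H\leq Cr^HS(2(t-s),x-x')$. So \eqref{holder} and the Burkholder and Minkowski inequalities give
\[
\|u(t,x)-X\|_m\leq C_m\e^{2/3},\qquad\|Y'\|_m\leq C_mr^{2H}=C_m\e^{4/3}.
\]
Fix $\theta\in(0,\frac23)$. Outside an event of probability $O(\e^d)$, we have $|Y'|\leq\e$ and $|u(t,x)-X|\leq\e^\theta$. Conditioning on the past and using {\bf P2}, we get
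\[
\P\{|u(t,x)-y|\leq\e\}\leq C(\e/r^H)^d\,\P\{|X-y|\leq2\e^\theta\}+C\e^d.
\]
Therefore $\pi(\e)\leq C\e^{d/3}\pi(3\e^\theta)+C\e^d$. If $\pi(\e)=O(\e^a)$ with $a\leq d$, it follows that $\pi(\e)=O(\e^{d/3+\theta a})$. Starting from $a=0$, these exponents increase to $d/(3-3\theta)$, which tends to $d$ as $\theta\uparrow\frac23$.
\end{proof}

\subsection{Truncated heat kernels}

Fix a smooth function $\vartheta$ on $\R^{1+k}$ that equals $1$ near the origin and has support in $\{\|p\|<1\}$. For $\varrho>0$, set
\[
G_\varrho(t,x)=\vartheta(t/\varrho^2,x/\varrho)\,S(t,x),\qquad\psi_\varrho=\cL(S-G_\varrho).
\]
The function $S-G_\varrho$ is smooth and vanishes for $t\leq0$. Hence $\psi_\varrho$ is smooth, and
\begin{equation}\label{split}
S=G_\varrho+S*\psi_\varrho.
\end{equation}
Both $G_\varrho$ and $\psi_\varrho$ are supported in $\{t\geq0,\ \|p\|\leq\varrho\}$. By scaling,
\begin{equation}\label{scale}
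\begin{aligned}
\|G_\varrho\|_{L^1}&\leq C\varrho^2,&\big\||G_\varrho|\big\|_\cH&\leq C\varrho^H,\\
\|\partial_x^\alpha\psi_\varrho\|_{L^1}&\leq C_\alpha\varrho^{-|\alpha|},\qquad&\big\||\partial_x^\alpha\psi_\varrho|\big\|_\cH&\leq C_\alpha\varrho^{H-2-|\alpha|}.
\end{aligned}
\end{equation}

\begin{lem}\label{sup}
Fix $\eta>0$ and a compact set $D\subset[0,T]\times\R^k$. There is $C$ with the following property. Let $\varrho\in(0,1]$ and $a>0$, and let $\Phi$ be predictable with $|\Phi|\leq a\1_D$. Then, with probability at least $1-C\varrho$, for all $p$ and all $|\alpha|\leq k$,
\[
|G_\varrho*(\Phi\dot F)(p)|\leq a\varrho^{H-\eta},\qquad|\partial_x^\alpha\psi_\varrho*(\Phi\dot F)(p)|\leq a\varrho^{H-2-|\alpha|-\eta}.
\]
Moreover, a.s., these fields vanish at every $p$ such that $\Phi=0$ on the ball $B(p,2\varrho)$.
\end{lem}

\begin{proof}
Let $X$ be one of these fields, divided by $a\varrho^H$ or by $a\varrho^{H-2-|\alpha|}$ respectively. By \eqref{bdg}, \eqref{scale}, Lemma \ref{incr} and scaling, $\|X(p)\|_m\leq C_m$ and $\|X(p)-X(p')\|_m\leq C_m(\|p-p'\|/\varrho)^H$ for $\|p-p'\|\leq\varrho$. By Kolmogorov's theorem, the supremum of $|X|$ over a ball of radius $\varrho$ has $L^m$-norm at most $C_m$. The field vanishes outside a union of $C\varrho^{-k-2}$ such balls. So $\P\{\sup|X|>\varrho^{-\eta}\}\leq C_m\varrho^{m\eta-k-2}$, and we take $m$ large.

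A stochastic integral vanishes a.s.\ on the event where its integrand vanishes. Apply this at a countable dense set of points and use continuity to get the last assertion.
\end{proof}

\subsection{Shifts of the noise}

\begin{lem}\label{girs}
Assume {\bf P1}. Let $g$ be a bounded predictable field with $\|g\|_*\leq\Theta$ a.s., and let $\bar u$ solve $\bar u=S*(\sigma(\bar u)(\dot F+g)+b(\bar u))$. Then for every Borel set $\mathcal A$,
\[
\P\{\bar u\in\mathcal A\}\leq e^{\Theta^2/2}\,\P\{u\in\mathcal A\}^{1/2}.
\]
\end{lem}

\begin{proof}
By duality, there is a predictable $g'$ with $\langle\phi,g'\rangle_\cH=\int\phi g$ for all $\phi$, and $\|g'\|_\cH=\|g\|_*$. Let $d\P'=\exp(-\int g'\,dF-\frac12\|g\|_*^2)\,d\P$. By Girsanov's theorem, $\dot F+g$ is a copy of the noise under $\P'$, so $\bar u$ has the law of $u$ under $\P'$. Since $\E'[(d\P/d\P')^2]\leq e^{\Theta^2}$, the Cauchy--Schwarz inequality concludes the proof.
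\end{proof}

\section{Construction of the coupling}

This section proves Theorem \ref{coupling}. We write $u=u^1$.

We may assume that $A$ is compact. Indeed, choose $M_0$ such that $A'=A\cap\{|y|\leq M_0+1\}$ is non-empty and $\sup_E|u|\leq M_0$ with probability close to $1$. The hypotheses hold for $A'$, and on this event $\dist(u,A')\wedge1=\dist(u,A)\wedge1$ on $E$.

\subsection{The controlled system}

Let $\kappa=d+2\gamma-\dim A-\dim E/H>0$. Fix $h\in(0,H)$ and $\eta\in(0,H/4)$ such that
\begin{equation}\label{exps}
\frac{k+2+4\eta}{h}\leq Q+\frac\kappa2.
\end{equation}
Choose $M$ with $E\subset[0,T]\times\{|x|\leq M\}$, and set $D_j=[0,T]\times\{|x|\leq M+j\}$. Let $\chi=\chi(x)$ be a smooth function with values in $[0,1]$ that equals $1$ on $D_2$ and vanishes outside $D_3$.

We measure the distance to the target by the continuous adapted field
\[
\delta(p)=\min\big(1,\ \dist(u(p),A)+\dist(p,E)^H\big).
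\]
It equals $1$ outside $D_1$. Fix an integer $N\geq1$, and partition $[0,T]\times\R^k$ into the predictable sets
\[
\Sigma_n=\{2^{-n-1}<\delta\leq2^{-n}\}\quad(0\leq n<N),\qquad\Sigma_N=\{\delta\leq2^{-N}\}.
\]
Let $n(p)$ be the index of the set that contains $p$. Given $\rho\in(0,\frac12)$, to be chosen small, set
\[
a_n=2^{-n\gamma},\qquad\rho_n=\rho\,2^{-n/h},\qquad\lambda_n=a_n\rho_n^{H-2-2\eta},\qquad L=\rho_N^{-3}.
\]
In each of the three sequences, ratios of consecutive terms are constant and independent of $\rho$. For a source $\mu$, define
\[
\cG\mu=\sum_{n=0}^NG_{\rho_n}*(\1_{\Sigma_n}\mu),\qquad\Psi\mu=\sum_{n=0}^N\psi_{\rho_n}*(\1_{\Sigma_n}\mu).
\]
By \eqref{split} and the stochastic Fubini theorem,
\begin{equation}\label{split2}
S*\mu=\cG\mu+S*\Psi\mu.
\end{equation}

Let $[\,\cdot\,]_a$ denote the projection of a vector or matrix onto the centered ball of radius $a$. We call such a truncation \emph{active} where it changes its argument. Set $K=\mathrm{Lip}(\sigma_2)+C_0+\sup|\sigma_1|+\sup|\sigma_2|$.

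Our unknowns are two predictable $\R^d$-valued fields $w$ and $R$. In terms of them, we set
\[
\tilde u=u+w,\qquad s=\sigma_2(\tilde u),\qquad\Xi=s-\sigma_1(u),\qquad B=b_2(\tilde u)-b_1(u),
\]
and then, successively,
\begin{align*}
\hat w&=S*\big(\1_{D_4^c}\,\Xi\dot F+\1_{D_4^c}B+\1_{D_6^c}[R]_1\big),\\
c&=\nabla\chi\cdot\nabla\hat w+\tfrac12(\Delta\chi)\,\hat w,\\
\mu&=\Phi\dot F+f,\quad\text{where }\ \Phi=\1_{D_4}[\Xi]_{Ka_{n(\cdot)}},\quad f=\big[\1_{D_4}B+\1_{D_6}R-c\big]_{\lambda_{n(\cdot)}},\\
g&=-\Psi(s^{-1}\mu).
\end{align*}
The equations to be solved are
\begin{equation}\label{system}
w=(1-\chi)\,\hat w+\cG\mu,\qquad R=\Psi\mu+s\,[g]_L.
\end{equation}

Here $\hat w$ carries the sources far from $E$, and $\mu$ collects the sources near $E$. The field $g$ will be the shift of the noise. It acts through the rough factor $s$, so it does not cancel $\Psi\mu$ exactly. The remainder $R$ is fed back as a new source.

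The source of $\hat w$ vanishes on $D_4$. Hence $\hat w$ is smooth and satisfies $\cL\hat w=0$ for $|x|<M+4$, with zero initial values. In particular $c$ is well defined, and $\cL(\chi\hat w)=-c$, that is,
\begin{equation}\label{comm}
\chi\hat w=-S*c.
\end{equation}

\begin{lem}\label{exist}
System \eqref{system} has a continuous adapted solution with bounded moments. For every $m$, there is $C_m$, independent of $N$ and $\rho$, such that
\[
\|\hat w(p)\|_m\leq C_m,\qquad\|\hat w(p)-\hat w(p')\|_m\leq C_m\|p-p'\|^H.
\]
\end{lem}

\begin{proof}
In the factor $s$ of the last term of \eqref{system}, replace $w$ by the right-hand side of the first equation. The right-hand sides are then built from $(w,R)$ by two kinds of operations.
\begin{itemize}
\item Pointwise maps that are Lipschitz uniformly in $(\omega,p)$. Indeed, in each product of two unknown factors, both are bounded and Lipschitz, by {\bf P1}, {\bf P2} and the truncations.
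\item Lebesgue and stochastic integrals over the past, against finitely many kernels whose absolute values have finite $L^1$- and $\cH$-norms. For $c$, these are $S$ and $\nabla S$ restricted to $|x|\geq1$.
\end{itemize}
Every dependence on $(w,R)$ passes through at least one integral. By \eqref{bdg}, the right-hand side is a contraction for the norm $\sup_pe^{-\Gamma t}(\|w(p)\|_m+\|R(p)\|_m)$ when $\Gamma$ is large, depending on $m$, $N$ and $\rho$. This gives a solution, and Kolmogorov's theorem gives continuity.

By \eqref{bdg} and \eqref{scale},
\[
\|\cG\mu(p)\|_m\leq C_m\sum_n\big(a_n\rho_n^H+\lambda_n\rho_n^2\big)\leq C_m,
\]
uniformly in $N$ and $\rho$. The fields $\Xi$ and $[R]_1$ are bounded, and $|B|\leq C(1+|u|+|\hat w|+|\cG\mu|)$. Gronwall's lemma then bounds $\|\hat w(p)\|_m$, and Lemma \ref{incr} bounds the increments.
\end{proof}

\subsection{A good event}

Let $V_n=\vol\{p\in D_7:\delta(p)\leq2^{1-n}\}$. For large $n$, a point counted in $V_n$ satisfies $\dist(p,E)\leq2^{(1-n)/H}$ and $\dist(u(p),A)\leq2^{1-n}$. Cover $E$ and $A$ by balls of these radii and apply Lemma \ref{small}. This gives
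\[
\E V_n\leq C\,2^{-n(Q-\dim E/H+d-\dim A-\kappa/4)}=C\,2^{-n(Q-2\gamma+3\kappa/4)}.
\]

Let $\Omega_N$ be the event on which the following three properties hold.
\begin{itemize}
\item[(i)] On $D_7$, the fields $u$ and $\hat w$ are bounded by $\Lambda$, and are $h$-H\"older with constant $\Lambda$ in the parabolic metric.
\item[(ii)] $V_n\leq\Lambda\,2^{-n(Q-2\gamma+2\kappa/3)}$ for all $n\geq0$.
\item[(iii)] For each $n\leq N$, the conclusions of Lemma \ref{sup} hold with $\varrho=\rho_n$ for the integrands $\1_{\Sigma_n}\Phi$ and $\1_{\Sigma_n}s^{-1}\Phi$, which are bounded by $Ca_n$.
\end{itemize}
By \eqref{holder}, Lemma \ref{exist}, Kolmogorov's theorem and Markov's inequality, we can fix $\Lambda$, independent of $N$ and $\rho$, such that (i) and (ii) hold with probability at least $1-\e/2$. Property (iii) fails with probability at most $C\sum_n\rho_n\leq C\rho$. Thus, for small $\rho$,
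\begin{equation}\label{goodprob}
\P(\Omega_N)\geq1-\e\qquad\text{for all }N.
\end{equation}

\subsection{Pathwise estimates}

\begin{prop}\label{path}
There are $\rho>0$ and $\Theta<\infty$, independent of $N$, such that \eqref{goodprob} holds and, on $\Omega_N$:
\begin{itemize}
\item[\textnormal{(a)}] $|w(p)|\leq\frac12\max(\delta(p),2^{-N})^{\gamma+1/2}$ for all $p\in D_2$;
\item[\textnormal{(b)}] no truncation is active at any point;
\item[\textnormal{(c)}] $\|g\|_*<\Theta$.
\end{itemize}
\end{prop}

\begin{proof}
We work on $\Omega_N$. Constants $C$ may depend on $\Lambda$, but not on $N$ or $\rho$. We decrease $\rho$ finitely many times, independently of $N$.

\vskip 8pt\noindent\emph{Step 1. Locality.} Let $q\in\Sigma_n$ and $\|p-q\|\leq2\rho_n$. Either $\delta(p)=\delta(q)=1$, or both points lie in $D_2$. In both cases, (i) gives
\[
|\delta(p)-\delta(q)|\leq(\Lambda+1)(2\rho)^h2^{-n}\leq2^{-n-2}.
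\]
Hence $|n(p)-n|\leq1$ and $\delta(p)\leq2^{1-n}$. By the last assertion of Lemma \ref{sup}, only the terms with $|n-n(p)|\leq1$ contribute to $\cG\mu(p)$, $\Psi\mu(p)$ and $g(p)$. Moreover, $\mu$ is supported in $D_6$, so
\[
g_n:=-\psi_{\rho_n}*(\1_{\Sigma_n}s^{-1}\mu)
\]
is supported in $D_7\cap\{\delta\leq2^{1-n}\}$, and $R$ is supported in $D_7$.

\vskip 8pt\noindent\emph{Step 2. The difference $w$.} Let $n=n(p)$. By Step 1, (iii), \eqref{scale} and the bound $|f|\leq\lambda_{n(\cdot)}$,
\begin{equation}\label{wbound}
|\cG\mu(p)|\leq Ca_n\rho_n^{H-2\eta}\leq C\rho^{H-2\eta}\,2^{-n(\gamma+1/2)},
\end{equation}
because $(H-2\eta)/h\geq\frac12$. On $D_2$ we have $w=\cG\mu$, and $2^{-n}\leq2\max(\delta(p),2^{-N})$. This proves (a) for small $\rho$. In particular, $|w(p)|\leq a_n$ on $D_2$.

If $n\geq1$, then $p\in D_1$, and {\bf P3} gives $|\Xi(p)|\leq\mathrm{Lip}(\sigma_2)|w(p)|+C_0\delta(p)^\gamma\leq Ka_n$. If $n=0$, then $|\Xi(p)|\leq K$. So the truncation of $\Xi$ is not active.

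Since $\tilde u=u+(1-\chi)\hat w+\cG\mu$, property (i) and \eqref{wbound} also give
\begin{equation}\label{osc}
|I_d-s(p)s(q)^{-1}|\leq C(\rho^h+\rho^{H-2\eta})=:\omega(\rho)
\end{equation}
for $p,q\in D_7$ with $\|p-q\|\leq\rho$. Note that $\omega(\rho)\to0$ as $\rho\to0$.

\vskip 8pt\noindent\emph{Step 3. The shift $g$.} By (iii) and \eqref{scale},
\begin{equation}\label{gbound}
|\partial_x^\alpha g_n|\leq C\lambda_n\rho_n^{-|\alpha|},\qquad|\alpha|\leq k.
\end{equation}
As $\lambda_n\leq\rho_n^{-2}$, Step 1 gives $|g|\leq C\rho_N^{-2}\leq L$. So the truncation of $g$ is not active.

Now use \eqref{dual} with $\varrho=\rho_n$, the identity $\beta=2-2H$, property (ii) and \eqref{exps}:
\[
\|g_n\|_*^2\leq C\rho_n^{\beta-k}\lambda_n^2V_n=Ca_n^2\rho_n^{-k-2-4\eta}V_n\leq C\rho^{-k-2-4\eta}\,2^{-n\kappa/6}.
\]
Summing the square roots proves (c), with $\Theta$ depending on $\rho$ but not on $N$.

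\vskip 8pt\noindent\emph{Step 4. The remainder $R$.} Since $[g]_L=g$, the second equation in \eqref{system} reads
\begin{equation}\label{Rform}
\begin{split}
R(p)={}&\Psi(\Phi\dot F)(p)-s(p)\,\Psi(s^{-1}\Phi\dot F)(p)\\
&+\int\psi_{\rho_{n(q)}}(p-q)\,\big(I_d-s(p)s(q)^{-1}\big)f(q)\,dq.
\end{split}
\end{equation}
Let $n=n(p)$. By (iii), the first line is at most $Ca_n\rho_n^{H-2-\eta}\leq C\rho^\eta\lambda_n$. By \eqref{osc}, the second line is at most $C\omega(\rho)\lambda_n$. Hence
\begin{equation}\label{Rbound}
|R(p)|\leq\tfrac12\lambda_{n(p)}.
\end{equation}

Next, let $\gamma'=(\gamma+1-2/H)^+\leq\gamma$. Since $(2-H+2\eta)/h\geq2/H-1$, we have
\[
\lambda_n\geq\rho^{-1}2^{-n\gamma'}.
\]
The interior gradient estimate for the heat equation and (i) give $|c|\leq C$. If $p\in D_4$ and $n=0$, then $|B(p)|\leq C$, by (i) and \eqref{wbound}. If $n\geq1$, then $c(p)=0$, and by {\bf P3},
\[
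|B(p)|\leq\mathrm{Lip}(b_2)\,a_n+|b_2(u(p))-b_1(u(p))|\leq C2^{-n\gamma'}.
\]
(When $\gamma'=0$, this follows from (i) alone.) In all cases, $\1_{D_4}|B|+|c|\leq C\rho\lambda_n\leq\frac12\lambda_n$. Together with \eqref{Rbound}, this shows that the truncation in $f$ is not active.

\vskip 8pt\noindent\emph{Step 5. The remainder far from $E$.} Let $p\notin D_5$. The first line of \eqref{Rform} vanishes, and $f=\1_{D_6}R$ on $B(p,\rho)$. Therefore
\[
|R(p)|\leq C\omega(\rho)\sup_{B(p,\rho)}|R|\leq\tfrac12\sup_{B(p,\rho)}|R|.
\]
Starting from $p\notin D_6$, we can iterate this inequality $\lfloor1/\rho\rfloor$ times without leaving $\Sigma_0$. By \eqref{Rbound}, we get $|R(p)|\leq2^{-\lfloor1/\rho\rfloor}\rho^{-2}\leq1$. So the truncation in $\hat w$ is not active either, and (b) is proved.
\end{proof}

\subsection{Proof of Theorem \ref{coupling}}

Fix $\rho$ and $\Theta$ as in Proposition \ref{path}. Let $\tau$ be the infimum of the times $t$ such that either $\|g\1_{[0,t]}\|_*\geq\Theta$, or some truncation is active on a subset of $[0,t]\times\R^k$ of positive measure. Set $\tau=T$ if there is no such $t$. Then $\tau$ is a stopping time for the usual right-continuous filtration, and $\tau=T$ on $\Omega_N$.

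By \eqref{system}, \eqref{comm} and \eqref{split2},
\[
w=\hat w+S*c+S*\mu-S*\big(R-s[g]_L\big).
\]
Up to time $\tau$, the truncations can be removed. The noise terms on the right then add up to $\Xi\dot F$, and the drift terms add up to
\[
\1_{D_4^c}B+\1_{D_6^c}R+c+\big(\1_{D_4}B+\1_{D_6}R-c\big)-R+sg=B+sg.
\]
Adding the equation for $u$, we find that, up to time $\tau$,
\[
\tilde u=S*\big(\sigma_2(\tilde u)(\dot F+g)+b_2(\tilde u)\big).
\]
Let $\bar u_N$ solve this equation on $[0,T]$ with $g$ replaced by the bounded field $[g]_L\1_{[0,\tau]}$. By the usual Gronwall argument, $\bar u_N=\tilde u$ up to time $\tau$. The new shift equals $g\1_{[0,\tau]}$ almost everywhere, so Lemma \ref{girs} gives
\begin{equation}\label{dom}
\P\{\bar u_N\in\mathcal A\}\leq e^{\Theta^2/2}\,\P\{u^2\in\mathcal A\}^{1/2}
\end{equation}
for all $N$ and all Borel sets $\mathcal A$.

By \eqref{dom}, the pairs $(u,\bar u_N)$ are tight. Let $(U,\tilde U)$ be a limit in law along a subsequence. Then $U$ has the law of $u^1$. The bound \eqref{dom} passes to $\tilde U$ for open sets, and then for Borel sets by outer regularity. So the law of $\tilde U$ is absolutely continuous with respect to that of $u^2$.

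Finally, consider the closed sets
\[
\mathcal K_j=\Big\{(\phi,\tilde\phi):\ |\phi-\tilde\phi|\leq\tfrac12\max\big(\dist(\phi,A)\wedge1,\ 2^{-j}\big)^{\gamma+1/2}\ \text{on }E\Big\}.
\]
By Proposition \ref{path}(a), $\P\{(u,\bar u_N)\in\mathcal K_j\}\geq1-\e$ for $N\geq j$. The same bound holds for $(U,\tilde U)$, since $\mathcal K_j$ is closed. These sets decrease with $j$, and letting $j\to\infty$ gives \eqref{close}. \hfill$\Box$

\section{Optimality of the threshold}

This section proves Theorem \ref{sharp}. Write $y=(y',y_d)$, and set $d'=d-1$ and $D=k+2-Hd'$. The assumption of the theorem is that $D>2\gamma H$. Fix $\kappa\in(0,1)$ with $2\gamma(H+\kappa)<D$, and set
\[
r_j=2^{-j!},\qquad\e_j=r_j^{H+\kappa},\qquad\varphi(y')=\sum_{j\geq j_0}\e_j^\gamma\min\big(1,(|y'|/\e_j-1)^+\big).
\]
Here $j_0$ is so large that $\e_{j+1}\leq\e_j/2\leq\frac14$ for $j\geq j_0$. The function $\varphi$ is Lipschitz, and $0\leq\varphi(y')\leq\min(1,2|y'|^\gamma)$. So
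\[
\sigma_2(y)=\operatorname{diag}(1,\dots,1,1+\varphi(y'))
\]
satisfies the hypotheses. The two solutions are $u^1=(v',v_d)$ and $u^2=(v',\tilde v_d)$, where $\tilde v_d=S*((1+\varphi(v'))\dot F^d)$.

Each trace consists of the set $Z=\{p\in E:v'(p)=0\}$ and the restriction of the last coordinate to $Z$. We shall estimate from it the local variance of that coordinate. Increasing $T$ if necessary, fix a compact neighbourhood $E'\subset(0,T]\times\R^k$ of $E$. The density of $v'(p)$ is bounded uniformly over $p\in E'$, so
\begin{equation}\label{volume}
\E\vol\{p\in E':|v'(p)|\leq\e\}\leq C\e^{d'}.
\end{equation}

\subsection{Clusters of zeros}

Let $\mathcal N(r)$ be the largest cardinality of an $r$-separated subset of $Z$. Since $v'$ is locally H\"older of every order below $H$, \eqref{volume} and the Borel--Cantelli lemma show that for each $D''>D$, a.s.,
\[
\mathcal N(r_j)\leq r_j^{-D''}\qquad\text{for all large }j.
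\]
For a lower bound, fix $D'\in(0,D)$. By Lemma \ref{lnd}, the density of $(v'(p),v'(q))$ is at most $C\|p-q\|^{-Hd'}$ for $p,q\in E$. Hence the measures $\e^{-d'}\1_E\1_{\{|v'|\leq\e\}}\,dp$ have total masses with first moments bounded below and second moments bounded above, and they have bounded expected $D'$-energies. By the Paley--Zygmund inequality and weak compactness, as in \cite{K85}, with positive probability $Z$ carries a non-zero measure of finite $D'$-energy. On this event, $\liminf_{r\to0}r^{D'}\mathcal N(r)>0$.

Set $\theta=\kappa/(11k)$, and choose an integer $M$ with $\theta(M-2)\geq\gamma(H+\kappa)$. Let $M_1$ be one more than the dimension of the space of polynomials on $\R^{1+k}$ of degree less than $M$. Dropping the index $j$, write
\[
r=r_j,\qquad\bar r=r^{1+\theta/2},\qquad a=\e_j^\gamma,\qquad n=\lceil r^{-D}\rceil.
\]
A \emph{cluster} is a set of $M_1$ points of $Z$ with diameter at most $2r$. Let $\Omega_0$ be the event that, for all large $j$, $Z$ contains $n$ disjoint clusters whose union is $\bar r$-separated. This event depends only on $Z$.

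We have $\P(\Omega_0)>0$. Indeed, take $D'<D<D''$ with $(1+\theta/2)D'>D''$. Cover $Z$ by $\mathcal N(r)$ balls of radius $r$, and distribute $\mathcal N(\bar r)$ points that are $\bar r$-separated among these balls. Grouping the points of each ball into clusters leaves out at most $M_1\mathcal N(r)$ points. The two bounds above then give at least $n$ clusters.

On $\Omega_0$, choose clusters $\{p_{il}:l\leq M_1\}$, $i\leq n$, and coefficients $c_{il}$ such that
\[
\sum_lc_{il}^2=1,\qquad\sum_lc_{il}\,\Pi(p_{il})=0\quad\text{for all polynomials $\Pi$ of degree less than }M.
\]
The admissible choices form a compact set. Taking the first one in lexicographic order makes the choice a Borel function of $Z$. Set
\[
\phi_i(q)=\sum_lc_{il}\,S(p_{il}-q).
\]
By Lemma \ref{lnd}, the Gram matrix $\Gamma$ of $\phi_1,\dots,\phi_n$ for $\|\cdot\|_\cH$ satisfies
\begin{equation}\label{gram}
\|\Gamma^{-1}\|\leq C\bar r^{-2H}=Cr^{-2H-H\theta}.
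\end{equation}

\subsection{The coefficient is almost constant near the clusters}

\begin{lem}\label{plateau}
Let $e=\varphi(v')-a$. Almost surely on $\Omega_0$, for all large $j$,
\[
\sum_{i\leq n}\|e\,\phi_i\|_\cH^2\leq Ca^2\,n\,r^{2H(1+\theta)}.
\]
\end{lem}

\begin{proof}
The kernel $S$ is smooth away from the origin and parabolically homogeneous of degree $-k$. By Taylor's formula and the choice of the $c_{il}$,
\[
|\phi_i(q)|\leq C\sum_lW(p_{il}-q),\qquad W(q)=\|q\|^{-k}\min(1,r/\|q\|)^M.
\]
The norm $\|\cdot\|_\cH$ is monotone on non-negative functions. If $\mathcal B$ lies in a ball of radius $\varrho$, then
\begin{equation}\label{ind}
\|\1_{\mathcal B}\|_\cH^2\leq C\varrho^{k-\beta}\vol(\mathcal B).
\end{equation}
Summing over dyadic shells, we see that the part of $W$ in $\{\|q\|\leq\varrho\}$ has norm at most $C(\varrho\wedge r)^H$. For $\varrho\geq r$, the part in $\{\|q\|\geq\varrho\}$ has norm at most $Cr^M\varrho^{H-M}$.

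Fix a point $p=p_{il}$. We bound the norm of $|e|\,W(p-\cdot)$ region by region.

On $\{\|p-q\|\geq r^{1-\theta}\}$, use $|e|\leq1$. The norm is at most $Cr^{H+\theta(M-H)}\leq Ca\,r^{H(1+\theta)}$, by the choice of $M$.

On $\{\|p-q\|<r^{1-\theta}\}$, we have $|v'(q)|\leq\e_{j-1}$ for large $j$. This is because $v'(p)=0$, $v'$ is H\"older continuous, and $\e_{j-1}=r^{(H+\kappa)/j}$. Hence, in this region,
\[
|e|\leq2\e_{j+1}^\gamma+a\1_{\{|v'|\leq2\e_j\}}\leq ar+a\1_{\{|v'|\leq2\e_j\}}.
\]
The term $ar$ contributes at most $Ca\,r^{H+1}$. The second term, restricted to $\{\|p-q\|\leq r^{1+\theta}\}$, contributes at most $Ca\,r^{H(1+\theta)}$.

There remains the second term on $\{r^{1+\theta}<\|p-q\|<r^{1-\theta}\}$, where $W\leq r^{-k(1+\theta)}$. The points $p_{il}$ are $\bar r$-separated, so each $q$ belongs to at most $Cr^{-3\theta(k+2)/2}$ of these regions. By \eqref{volume} and the Borel--Cantelli lemma, $\vol\{q\in E':|v'(q)|\leq2\e_j\}\leq\e_j^{d'}r^{-\theta}$ for large $j$. So by \eqref{ind}, the sum over all $p_{il}$ of the squared norms is at most
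\[
Ca^2\,r^{-k-\beta+(H+\kappa)d'-9k\theta}\leq Ca^2\,n\,r^{2H+\kappa-9k\theta}.
\]
Since $\kappa-9k\theta\geq2\theta\geq2H\theta$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}

For a real function $\zeta$ on $Z$, define
\[
Y_j(\zeta)=\Gamma^{-1/2}\Big(\sum_lc_{il}\,\zeta(p_{il})\Big)_{i\leq n},\qquad X_j(\zeta)=\frac{|Y_j(\zeta)|-\sqrt n}{a\sqrt n}.
\]
When $\zeta$ is the last coordinate of a solution, $X_j(\zeta)$ is a Borel function of the trace.

Condition on $F^1,\dots,F^{d-1}$ and work on $\Omega_0$. Then $Y_j(v_d)$ is a standard Gaussian vector in $\R^n$, so $X_j(v_d)$ has second moment at most
\[
2/(a^2n)\leq2\,r_j^{D-2\gamma(H+\kappa)}.
\]
This is summable in $j$, and therefore $X_j(v_d)\to0$ a.s.\ on $\Omega_0$.

On the other hand, $\tilde v_d=(1+a)v_d+S*(e\dot F^d)$. So $Y_j(\tilde v_d)=(1+a)Y_j(v_d)+Y_j'$. By \eqref{gram} and Lemma \ref{plateau}, the conditional second moment of $|Y_j'|$ is at most
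\[
\|\Gamma^{-1}\|\sum_i\|e\,\phi_i\|_\cH^2\leq Ca^2\,n\,r_j^{H\theta}
\]
for large $j$. Hence $|Y_j'|/(a\sqrt n)\to0$, and $X_j(\tilde v_d)\to1$ a.s.\ on $\Omega_0$.

Consider the two Borel sets of traces for which $\Omega_0$ occurs and $X_j$ tends to $0$, respectively to $1$. Each has probability $\P(\Omega_0)>0$ for one system and probability $0$ for the other. \hfill$\Box$

\appendix
\section{Appendix}

\begin{lem}\label{incr}
Let $p,p'\in[0,T]\times\R^k$ with $r=\|p-p'\|\leq1$, and let $\phi=|S(p-\cdot)-S(p'-\cdot)|$. Then $\|\phi\|_\cH\leq Cr^H$ and $\|\phi\|_{L^1}\leq Cr$.
\end{lem}

\begin{proof}
Let $p=(t,x)$ be the later point, and write $q=(t-s,y)$. The function $S(s,\cdot)$ has integral $1$, and its squared spatial $\cH$-norm is $Cs^{-\beta/2}$. Bounding the two kernels separately, we see that the region $s\leq4r^2$ contributes at most $Cr^{2H}$ to $\|\phi\|_\cH^2$ and $Cr^2$ to $\|\phi\|_{L^1}$.

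For $s>4r^2$, the mean value theorem gives $\phi(q)\leq Crs^{-1/2}S(4s,x-y)$. This region contributes at most $Cr^2\int_{4r^2}^\infty s^{-1-\beta/2}ds=Cr^{2H}$ and $Cr\int_0^Ts^{-1/2}ds$ respectively.
\end{proof}

The last lemma is a form of strong local nondeterminism; compare \cite{LX23a}.

\begin{lem}\label{lnd}
Let $t_0>0$ and $0<\varrho\leq\sqrt{t_0}$. If the points $p_l\in[t_0,T]\times\R^k$ are $\varrho$-separated, then for all real $c_l$,
\[
\E\Big[\Big(\sum_lc_l\,v_1(p_l)\Big)^2\Big]=\Big\|\sum_lc_l\,S(p_l-\cdot)\Big\|_\cH^2\geq C^{-1}\varrho^{2H}\sum_lc_l^2.
\]
\end{lem}

\begin{proof}
Let $\varphi$ be smooth and supported in $\{\|p\|<\frac12\}$, with $\varphi(0)=1$. Set
\[
\zeta(t,x)=\sum_lc_l\,\varphi\big((t-t_l)/\varrho^2,(x-x_l)/\varrho\big).
\]
The terms have disjoint supports in $\{t>0\}$, and $\zeta=S*\cL\zeta$. Therefore
\[
\sum_lc_l^2=\sum_lc_l\,\zeta(p_l)\leq\Big\|\sum_lc_l\,S(p_l-\cdot)\Big\|_\cH\,\|\cL\zeta\|_*.
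\]
By \eqref{dual}, $\|\cL\zeta\|_*^2\leq C\varrho^{\beta-k}\varrho^{-4}\varrho^{k+2}\sum_lc_l^2=C\varrho^{-2H}\sum_lc_l^2$.
\end{proof}

\end{document}
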